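\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Ex}[1]{\mathbb{E}\left[#1\right]}
\renewcommand{\Pr}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hmin}{H_{\min}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}

\title{Nearly optimal randomness extractors that fail against quantum side information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been asked whether every seeded randomness extractor remains secure against quantum side information, provided that one allows a constant factor more entropy and a polynomial loss in the error. We show that the answer is no.

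For every fixed $\delta>0$ we prove the existence of strong extractors on $n$ bits with error $\eps$, entropy requirement $O(\log(1/\eps))$, seed length $\log n+O(\log(1/\eps))$ and optimal entropy loss, whose output can be distinguished from uniform almost perfectly by an adversary who stores $\delta n$ qubits. Thus a bounded amount of entropy may suffice against classical adversaries, while $(1-\delta)n$ bits do not suffice against quantum ones.

It follows that the general security bound of Berta, Fawzi and Scholz must depend exponentially on the output length. We also deduce that a sampler with exponentially small error for all scalar functions may fail with probability one for a matrix-valued function.

The proof rests on a hashed form of the hidden matching problem, in which the classical error is exponentially small and the quantum attack still succeeds.
\end{abstract}

\section{Introduction}

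A {\em randomness extractor} \cite{NZ} turns a weakly random string $X\in\bits^n$ and a short uniform seed $Y\in\bits^d$ into a string $\Ext(X,Y)\in\bits^m$ that is close to uniform even when the seed is revealed. One speaks of a $(k,\eps)$-extractor if the error is at most $\eps$ whenever $X$ has min-entropy at least $k$.

In privacy amplification, the entropy of $X$ is measured relative to an adversary who holds some information about it. If this information is classical, one can condition on its value, and every extractor works with essentially the same parameters. Extractors that also work when the information is quantum are called {\em quantum-proof}. The basic problem about this notion is whether it is substantially stronger than the classical one.

\begin{question}\label{q:main}
Is every $(k,\eps)$-extractor quantum-proof with comparable parameters? For instance, is it always a quantum-proof $(k',\eps')$-extractor with
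$$k'=O(k+\log(1/\eps))\quad\mbox{and}\quad \eps'=O(m\sqrt{\eps})\,?$$
\end{question}

Question \ref{q:main} is discussed by Ta-Shma \cite{TS} and by Berta, Fawzi and Scholz \cite{BFS,BFS2}. A positive answer would allow the classical theory of extractors to be used in quantum cryptography without a new proof for each construction. We answer it in the negative. (The definitions are recalled in Section \ref{sec:prelim}.)

\begin{theorem}[Informal version]\label{thm:intro}
For each $\delta>0$ there is a constant $C$ such that the following holds. If $0<\eps\leq 1/2$ and $n\geq k\geq C\log(1/\eps)$, then there is a $(k,\eps)$-extractor with
$$d\leq \log n+C\log(1/\eps)\quad\mbox{and}\quad m=k-2\log(1/\eps)-O(1)$$
whose output can be distinguished from uniform, with advantage $1-2\eps$, by an adversary who stores $\delta n$ qubits about a uniform input. Given these qubits, the input still has min-entropy at least $(1-\delta)n$.
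\end{theorem}

Theorem \ref{thm:main} below gives explicit constants and allows $\delta$ to depend on $n$. By the lower bounds of Radhakrishnan and Ta-Shma \cite{RT}, the output length is optimal up to an additive constant. For $k\leq n/2$, the seed length is optimal apart from the coefficient of $\log(1/\eps)$.

Several particular extractors are known to be quantum-proof, among them two-universal hashing \cite{RK} and Trevisan's extractor \cite{DPVR}. For arbitrary extractors less is known. K\"onig and Terhal \cite{KT} answered Question \ref{q:main} positively for $m=1$. Berta, Fawzi and Scholz \cite{BFS} showed that every $(k,\eps)$-extractor is quantum-proof with
\begin{equation}\label{eq:BFS}
k'=k+\log(1/\eps)+O(1),\qquad \eps'=O(2^{m/2}\sqrt{\eps}).
\end{equation}
We will see in Corollary \ref{cor:exp} that the factor $2^{m/2}$ cannot be replaced by $2^{o(m)}$, even if $k'$ is allowed to be an arbitrary function of $k$ and $\eps$.

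The closest earlier result is due to Gavinsky, Kempe, Kerenidis, Raz and de Wolf \cite{GKKRW}, who found the first extractor that is not quantum-proof with its classical parameters. Its seed is a partial matching on the coordinates of $X$, and its output lists the parities of the matched pairs. This example leaves Question \ref{q:main} open for two reasons. First, it extracts only from sources with entropy close to $n$, so that no source has entropy $2k$. Second, its classical error is at least inverse polynomial in $n$, since a single stored parity appears in the output with probability of order $m/n^2$. Theorem \ref{thm:intro} removes both limitations at once.

\subsection{A separation with exponentially small error}

It will be convenient to describe quantum adversaries by the following matrix conditions. An {\em $(r,\eps)$-attack} on a function $\Ext:\bits^n\times\bits^d\to\bits^m$ consists of unit vectors $\psi_x\in\C^r$ and $r\times r$ Hermitian matrices $0\preceq F(y,z)\preceq I$ such that, for all $x$ and $y$,
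\begin{equation}\label{eq:attack}
\psi_x^*\,F(y,\Ext(x,y))\,\psi_x\geq 1-\eps
\qquad\mbox{and}\qquad
2^{-m}\sum_{z\in\bits^m}F(y,z)\preceq \eps I.
\end{equation}
The adversary stores $\psi_x$ and later uses $F(y,z)$ to test whether $z$ is the output for the seed $y$. The true output is almost always accepted and a random one is almost always rejected.

Our main tool is the following separation. It concerns sources of high entropy.

\begin{theorem}\label{thm:tool}
Let $b\geq 2$, $s\geq 1$ and $n$ be integers. Set $\ell=8b^2s$, assume $n\geq\ell$, and define
$$N=24bn,\qquad d=\ell+\lceil\log(3N)\rceil,\qquad \eta=2^{1-s/4}.$$
There is a function $E:\bits^N\times\bits^d\to\bits^{\ell-s}$ such that:
\begin{enumerate}
\item $E$ is an $(N-2n,\eta)$-extractor;
\item there is an $(r,\eta)$-attack on $E$ with $\log r\leq 120\,n\,(\log b)/b$.
\end{enumerate}
\end{theorem}

The function $E$ computes the parities of $\ell$ random pairs of input bits and hashes them down to $\ell-s$ bits. The reason for this design is roughly as follows. An adversary who stores a fraction $\gamma$ of the input bits learns a fraction $\gamma^2$ of the parities, whereas $\gamma N$ qubits reveal a fraction of order $\gamma/\log(1/\gamma)$. We choose $s/\ell$ between these two quantities. The hash then erases the classical knowledge up to an exponentially small error, but it does not erase the quantum knowledge.

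Theorem \ref{thm:tool} separates the two kinds of adversary in terms of the amount of entropy they must remove from the source. To obtain Theorem \ref{thm:intro}, we restrict $E$ to $2^n$ random inputs. A classical adversary must then remove nearly all of the available entropy, while the quantum attack is unaffected.

The ingredients of these arguments have clear precedents. Learning parities of pairs from a short quantum state is the hidden matching idea of Bar-Yossef, Jayram and Kerenidis \cite{BJK}, and hypercontractivity was used for the classical side of that problem in \cite{GKKRW}. Our states are a qubit version of the coherent-state encoding of Arrazola and L\"utkenhaus \cite{AL}, compressed in the manner of Schumacher \cite{Sch}. The hashing is analyzed as in the leftover hash lemma \cite{ILL}, and the restriction step uses Zuckerman's correspondence between extractors and samplers \cite{Z}. To our knowledge, what is new is the use of hashing and restriction to amplify the separation of \cite{GKKRW}.

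\subsection{Organization}

Section \ref{sec:prelim} collects definitions and standard inequalities. In Section \ref{sec:main} we state the main result precisely and derive it from Theorem \ref{thm:tool}. Matrix-valued samplers are treated in Section \ref{sec:samplers}. Theorem \ref{thm:tool} is proven in Section \ref{sec:tool}, and Section \ref{sec:final} lists some questions that remain open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\log$ for the logarithm in base $2$ and $[N]$ for $\{1,\dots,N\}$, and we identify $\bits^N$ with $\F_2^N$. For Hermitian matrices, $A\preceq B$ means that $B-A$ is positive semi-definite. The largest eigenvalue of $A$ is $\lambda_{\max}(A)$ and its trace norm is $\|A\|_1$.

\subsection{Extractors}

A random variable $X$ has {\em min-entropy at least $k$} if it takes each value with probability at most $2^{-k}$. Throughout the paper, $Y$ is a uniform seed that is independent of everything else.

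A {\em test} is a subset $T\subset\bits^d\times\bits^m$, and $\mu(T)=|T|/2^{d+m}$ is its density. We call $\Ext:\bits^n\times\bits^d\to\bits^m$ a {\em $(k,\eps)$-extractor} if
\begin{equation}\label{eq:extractor}
\Pr{(Y,\Ext(X,Y))\in T}\leq \mu(T)+\eps
\end{equation}
for every test $T$ and every $X$ of min-entropy at least $k$. Equivalently, $(Y,\Ext(X,Y))$ is $\eps$-close to uniform in total variation. In the usual terminology, all our extractors are {\em strong}.

We will only consider integer $k$. In that case every distribution of min-entropy at least $k$ is a mixture of uniform distributions on sets of size $2^k$, so it suffices to check (\ref{eq:extractor}) for these.

We also recall a consequence of the Cauchy--Schwarz inequality. The total variation distance from a distribution $P$ on a finite set $\Omega$ to the uniform one is at most
\begin{equation}\label{eq:collision}
\frac12\Big(|\Omega|\sum_{\omega\in\Omega}P(\omega)^2-1\Big)^{1/2}.
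\end{equation}

\subsection{Quantum side information}

Side information about $X$ is a system $Q$ that is in the state $\sigma_x$, a density matrix, when $X=x$. The conditional min-entropy $\Hmin(X|Q)$ is minus the logarithm of the best probability of guessing $X$ from $Q$:
$$2^{-\Hmin(X|Q)}=\max\Big\{\sum_x\Pr{X=x}\tr(M_x\sigma_x)\,:\,M_x\succeq0,\ \sum_xM_x=I\Big\}.$$
Let $\sigma_{\rm real}$ be the joint state of $(Y,\Ext(X,Y),Q)$, and let $\sigma_{\rm ideal}$ be the state in which $\Ext(X,Y)$ is replaced by an independent uniform string. We call $\Ext$ a {\em quantum-proof $(k,\eps)$-extractor} if $\frac12\|\sigma_{\rm real}-\sigma_{\rm ideal}\|_1\leq\eps$ whenever $\Hmin(X|Q)\geq k$.

\begin{lemma}\label{lem:attack}
If there is an $(r,\eps)$-attack on $\Ext$, then $\Ext$ is not a quantum-proof $(k',\eps')$-extractor for any $k'\leq n-\log r$ and $\eps'<1-2\eps$.
\end{lemma}

\begin{proof}
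Let $X$ be uniform and let $\sigma_x=\psi_x\psi_x^*$. For any $M_x$ as above,
$$2^{-n}\sum_x\psi_x^*M_x\psi_x\leq 2^{-n}\sum_x\tr(M_x)=2^{-n}r.$$
Hence $\Hmin(X|Q)\geq n-\log r$. Consider the measurement that reads $(y,z)$ and then accepts according to $F(y,z)$. By (\ref{eq:attack}), it accepts $\sigma_{\rm real}$ with probability at least $1-\eps$ and $\sigma_{\rm ideal}$ with probability at most $\eps$. Therefore $\frac12\|\sigma_{\rm real}-\sigma_{\rm ideal}\|_1\geq1-2\eps$.
\end{proof}

We will also use the standard formula for the trace distance between pure states. It implies that, for unit vectors $\psi,\varphi$ and $0\preceq\Pi\preceq I$,
\begin{equation}\label{eq:pure}
|\psi^*\Pi\psi-\varphi^*\Pi\varphi|\leq\sqrt{1-|\psi^*\varphi|^2}.
\end{equation}

\subsection{Probabilistic inequalities}

Let $S$ be a sum of $t$ independent random variables with values in $[0,1]$. The Chernoff--Hoeffding bounds state that
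\begin{align}
\Pr{S\geq(1+\theta)\nu}&\leq e^{-\theta^2\nu/3}&&\mbox{for }\nu\geq\Ex{S}\mbox{ and }0<\theta\leq1,\label{eq:upper}\\
\Pr{S\leq\nu/2}&\leq e^{-\nu/8}&&\mbox{for }0\leq\nu\leq\Ex{S},\label{eq:lower}\\
\Pr{S\geq\Ex{S}+\theta t}&\leq e^{-2\theta^2t}&&\mbox{for }\theta>0.\label{eq:hoeffding}
\end{align}

Finally, we need the two-function form of the Bonami--Beckner hypercontractive inequality \cite[Chapters 9 and 10]{OD}. If $u,u'$ are independent and uniform on $\{-1,1\}^N$, then for all $f,g\geq0$ and $0\leq\tau\leq1$,
\begin{equation}\label{eq:hyper}
\mathbb{E}\Big[f(u)\,g(u')\prod_{i=1}^N(1+\tau u_iu_i')\Big]\leq\|f\|_{1+\tau}\,\|g\|_{1+\tau},
\end{equation}
where the norms are taken with respect to the uniform probability measure.

\section{Extractors that are not quantum-proof}\label{sec:main}

Here is the precise form of Theorem \ref{thm:intro}.

\begin{theorem}\label{thm:main}
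Let $0<\eps\leq1/2$, let $b\geq2$ be an integer and set $\ell=32\,b^2\lceil\log(6/\eps)\rceil$. For all integers $n\geq k\geq3\ell$ there is a $(k,\eps)$-extractor $\Ext:\bits^n\times\bits^d\to\bits^m$ with
$$\log(4n/\eps^2)\leq d\leq\log n+2\ell,\qquad m=k-\lceil2\log(1/\eps)\rceil-2,$$
on which there is an $(r,\eps)$-attack with $\log r\leq120\,n\,(\log b)/b$.
\end{theorem}

Given $\delta\in(0,1)$, let $b_\delta$ be the least integer $b\geq2$ with $120(\log b)/b\leq\delta$. Theorem \ref{thm:intro} follows by taking $b=b_\delta$ and applying Lemma \ref{lem:attack}, and its constant is $C=O(\delta^{-2}\log^2(2/\delta))$.

Two choices of the parameters deserve to be recorded before we turn to the proof. The first is $\eps=n^{-\log n}$ and $k=3\ell$.

\begin{corollary}\label{cor:poly}
Fix $\delta\in(0,1)$. For all large $n$ there is a $(k,n^{-\log n})$-extractor on $n$ bits, with $k$, $d$ and $m$ all $O(\log^2n)$, that is not a quantum-proof $((1-\delta)n,1/2)$-extractor.
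\end{corollary}

This answers Question \ref{q:main}. It also rules out the weaker statement in which $k'=(k+\log(n/\eps))^A$ and $\eps'=n^A\eps^{1/A}$, for any constant $A$.

For the second choice, set $c=1/(200\,b_\delta^2)$ and $\eps=2^{-ck}$. If $k\geq4/c$, then $\eps\leq1/16$ and $3\ell\leq96\,b_\delta^2(ck+4)\leq k$. We obtain the following.

\begin{corollary}\label{cor:exp}
For every $\delta\in(0,1)$ there is $c>0$ such that, for all $n\geq k\geq4/c$, some $(k,2^{-ck})$-extractor on $n$ bits with $k/2\leq m\leq k$ is not a quantum-proof $((1-\delta)n,1/2)$-extractor.
\end{corollary}

Since $n$ may be arbitrarily large compared with $k$, the factor $2^{m/2}$ in (\ref{eq:BFS}) cannot be replaced by $2^{o(m)}$, whatever function of $k$ and $\eps$ is used for $k'$.

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $s=4\lceil\log(6/\eps)\rceil$, so that $\ell=8b^2s$ and $2^{-s/4}\leq\eps/6$. Let $E$, $N$, $d$ and $\eta$ be given by Theorem \ref{thm:tool}, and write $D=2^d$ and $m_0=\ell-s$. By the definition of $d$,
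\begin{equation}\label{eq:D}
\frac{4n}{\eps^2}\leq 2^sn\leq D\leq144\,b\,2^{\ell}n\leq2^{2\ell}n.
\end{equation}
This gives the stated bounds on $d$. We will modify $E$ twice without changing its seed.

\medskip\noindent{\em Restricting the inputs.} Fix a test $T\subset\bits^d\times\bits^{m_0}$ and let
$$B_T=\left\{v\in\bits^N\,:\,\Pr{(Y,E(v,Y))\in T}>\mu(T)+\eta\right\}.$$
We have $|B_T|<2^{N-2n}$, since otherwise the uniform distribution on $B_T$ would contradict the first assertion of Theorem \ref{thm:tool}.

Let $G:\bits^n\to\bits^N$ be a uniformly random function, and let $K_0$ be the least integer greater than $D2^{m_0}/n$. The probability that $G$ maps $K_0$ or more strings into $B_T$ is at most
$$(2^n)^{K_0}\,(2^{-2n})^{K_0}=2^{-nK_0}<2^{-D2^{m_0}}.$$
There are exactly $2^{D2^{m_0}}$ tests. Hence we may fix $G$ so that, for all tests $T$,
$$|G^{-1}(B_T)|\leq\frac{D2^{m_0}}{n}\leq2^{3\ell-s},$$
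where we used (\ref{eq:D}). Define $E_0(x,y)=E(G(x),y)$. If $X$ has min-entropy at least $k\geq3\ell$, then $\Pr{G(X)\in B_T}\leq2^{-s}$, and so
$$\Pr{(Y,E_0(X,Y))\in T}\leq\mu(T)+\eta+2^{-s}\leq\mu(T)+3\cdot2^{-s/4}\leq\mu(T)+\frac{\eps}{2}.$$
Thus $E_0$ is a $(k,\eps/2)$-extractor.

\medskip\noindent{\em Lengthening the output.} This step is the usual probabilistic construction of extractors (cf.\ \cite{RT}). Note that $m\geq k-s\geq m_0$. Let $R:\bits^n\times\bits^d\to\bits^{m-m_0}$ be a uniformly random function and set
$$\Ext(x,y)=(E_0(x,y),R(x,y)).$$
Fix a set $A\subset\bits^n$ of size $K=2^k$ and a test $T\subset\bits^d\times\bits^m$. Let $S$ be the number of pairs $(x,y)\in A\times\bits^d$ with $(y,\Ext(x,y))\in T$. This is a sum of $KD$ independent indicators. If $X$ is uniform on $A$ and $U$ is an independent uniform string of length $m-m_0$, then
$$\frac{\Ex{S}}{KD}=\Pr{(Y,E_0(X,Y),U)\in T}\leq\mu(T)+\frac{\eps}{2},$$
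because $(Y,E_0(X,Y),U)$ is $(\eps/2)$-close to uniform. By (\ref{eq:hoeffding}),
$$\Pr{\frac{S}{KD}>\mu(T)+\eps}\leq e^{-\eps^2KD/2}.$$
We have $n\leq\eps^2D/4$ by (\ref{eq:D}), and $2^m\leq\eps^2K/4$ by the choice of $m$. The number of pairs $(A,T)$ is therefore at most
$$2^{nK+D2^m}\leq2^{\eps^2KD/2}<e^{\eps^2KD/2}.$$
It follows that some choice of $R$ makes $\Ext$ a $(k,\eps)$-extractor.

\medskip\noindent{\em The attack.} Let $\psi_v$ and $F(y,z)$ form the $(r,\eta)$-attack on $E$. To the input $x$ we assign the vector $\psi_{G(x)}$. To the seed $y$ and the output $(z,z')\in\bits^{m_0}\times\bits^{m-m_0}$ we assign the matrix $F(y,z)$. The conditions (\ref{eq:attack}) hold for every input of $E$, so they carry over to $\Ext$. Since $\eta\leq\eps$, this is an $(r,\eps)$-attack.
\end{proof}

\begin{remark}[Comparison with classical storage]
Suppose that $X$ is uniform and that a classical adversary stores $n-k-\lceil\log(1/\eps)\rceil$ bits about it. With probability at least $1-\eps$, the conditional law of $X$ given these bits has min-entropy at least $k$. The output of the extractor in Theorem \ref{thm:main} is then $2\eps$-close to uniform from the adversary's point of view. For fixed $\eps$ and $\delta$, and with $k=3\ell$, storing all but a constant number of bits is therefore of little use, whereas storing $\delta n$ qubits breaks the extractor.
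\end{remark}

\section{Application to matrix-valued samplers}\label{sec:samplers}

Let $\Omega$ be a finite set and let $F$ map $\Omega$ to $r\times r$ matrices with $0\preceq F(\omega)\preceq I$. Given points $\omega_1,\dots,\omega_D\in\Omega$, write
$$\Delta(F)=\frac1D\sum_{i=1}^DF(\omega_i)-\frac1{|\Omega|}\sum_{\omega\in\Omega}F(\omega).$$

For independent uniform points, passing from scalars to matrices costs little. Indeed, Oliveira \cite[Corollary 7.1]{Oli} shows that independent, centered $r\times r$ Hermitian matrices $X_i$ of norm at most $1$ satisfy
$$\mathbb{P}\Big(\lambda_{\max}\Big(\sum_iX_i\Big)\geq t\Big)\leq r\,e^{-t^2/(8\sigma^2+4t)},\qquad\sigma^2=\lambda_{\max}\Big(\sum_i\Ex{X_i^2}\Big).$$
Taking $t=D/2$ and using $\sigma^2\leq D$ gives
\begin{equation}\label{eq:independent}
\Pr{\lambda_{\max}(\Delta(F))\geq1/2}\leq r\,e^{-D/40}.
\end{equation}
Bounds of the same kind hold for some dependent samples, such as expander walks \cite{GLSS}. One may ask whether a matrix bound follows from scalar bounds alone, at the price of a power of $r$ in the probability and a power of $\log r$ in the accuracy. It does not.

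\begin{theorem}\label{thm:sampler}
For every $\delta\in(0,1)$ there is $c>0$ such that the following holds for all large even $n$. There are a finite set $\Omega$ and random points $\omega_1,\dots,\omega_D\in\Omega$, with $D\geq2^{cn}$, such that:
\begin{enumerate}
\item every $f:\Omega\to[0,1]$ satisfies $\Pr{|\Delta(f)|>2^{-cn}}\leq2^{1-n/2}$;
\item for some $F$ as above with $r\leq2^{\delta n}$, we have $\lambda_{\max}(\Delta(F))\geq1/2$ with probability one.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:main} with $b=b_\delta$, $k=n/2$ and $\eps=2^{-cn}$, where $c=1/(400\,b_\delta^2)$. These parameters are admissible by the computation preceding Corollary \ref{cor:exp}. Let $\Omega=\bits^d\times\bits^m$. Choose $x\in\bits^n$ uniformly and take the $D=2^d$ points $(y,\Ext(x,y))$, $y\in\bits^d$.

Fewer than $2^k$ strings $x$ give $\Delta(f)>\eps$. Otherwise, for $X$ uniform on these strings, $f$ would distinguish $(Y,\Ext(X,Y))$ from uniform with advantage greater than $\eps$. The same applies to $1-f$, which proves the first assertion.

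For the second, let $F$ come from the attack. By (\ref{eq:attack}), $\psi_x^*\Delta(F)\psi_x\geq1-2\eps\geq1/2$ for every $x$.
\end{proof}

For the same $r$ and $D$, the right-hand side of (\ref{eq:independent}) is doubly exponentially small in $n$.

\section{Hashed hidden matching}\label{sec:tool}

We now prove Theorem \ref{thm:tool}. We keep its notation and write $D=2^d$ and $m_0=\ell-s$. Note that $N\geq48\ell$.

\subsection{Correlations inside a large set}

For $w\in\F_2^N$, define
$$\beta(w)=\frac1N\sum_{i=1}^N(-1)^{w_i}.$$
Thus $\beta(v+v')$ is the correlation between the strings $v$ and $v'$. The next lemma shows that, within a set of density $2^{-2n}$, this correlation is $O(n/N)$ up to Gaussian fluctuations. A union bound would only give $O(\sqrt{n/N})$, which is too weak for our purposes.

\begin{lemma}\label{lem:correlation}
Let $V,V'$ be independent and uniform on a set $A\subset\F_2^N$ with $|A|\geq2^{N-2n}$, and let $\gamma=3n/N=1/(8b)$. Then for all $t\geq0$,
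\begin{equation}\label{eq:tail}
\Pr{|\beta(V+V')|\geq\gamma+t}\leq2e^{-Nt^2/2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:mgf}
\Ex{e^{\ell\beta(V+V')^2}}\leq2\cdot2^{s/2}.
\end{equation}
\end{lemma}

\begin{proof}
Identify $v\in\F_2^N$ with the sign vector $u=((-1)^{v_i})_{i\in[N]}$. Let $\alpha=|A|/2^N$ and let $f$ be $\alpha^{-1}$ times the indicator of $A$. With $\tau=\tanh t\leq t$ we have
$$e^{tu_iu_i'}=\cosh(t)\,(1+\tau u_iu_i')\qquad\mbox{and}\qquad\|f\|_{1+\tau}=\alpha^{-\tau/(1+\tau)}\leq2^{2nt}.$$
Inequality (\ref{eq:hyper}) with $g=f$ gives
$$\Ex{e^{tN\beta(V+V')}}\leq\cosh(t)^N\,2^{4nt}\leq e^{Nt^2/2+3nt}=e^{Nt^2/2+N\gamma t}.$$
By Markov's inequality, $\Pr{\beta(V+V')\geq\gamma+t}\leq e^{-Nt^2/2}$. The choice $g(u')=f(-u')$ gives the same bound for $-\beta(V+V')$, and (\ref{eq:tail}) follows.

Now let $W=\max\{|\beta(V+V')|-\gamma,0\}$, so that $\beta(V+V')^2\leq2\gamma^2+2W^2$. By (\ref{eq:tail}),
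$$\Ex{e^{2\ell W^2}}=1+\int_0^\infty2\ell\,e^{2\ell a}\,\Pr{W^2>a}\,da\leq1+\frac{4\ell}{N/2-2\ell}\leq2.$$
Since $2\ell\gamma^2=s/4$ and $e^{s/4}\leq2^{s/2}$, this proves (\ref{eq:mgf}).
\end{proof}

\subsection{The extractor}

Let $\pi=((i_1,j_1),\dots,(i_\ell,j_\ell))$ be a list of pairs of elements of $[N]$. Define a linear map $L_\pi:\F_2^N\to\F_2^\ell$ by
$$(L_\pi v)_t=v_{i_t}+v_{j_t}\qquad(t\in[\ell]).$$
Call the $t$-th pair {\em clean} if each of $i_t$ and $j_t$ occurs exactly once among the $2\ell$ entries of $\pi$. Call $\pi$ {\em admissible} if at least $\ell/2$ of its pairs are clean. When the $2\ell$ entries are independent and uniform, a given pair fails to be clean with probability at most $4\ell/N\leq1/12$. By Markov's inequality, at least half of all lists are admissible.

To each seed $y$ we will attach an admissible list $\pi_y$ and a matrix $H_y\in\F_2^{m_0\times\ell}$, and we will set
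\begin{equation}\label{eq:defE}
E(v,y)=H_yL_{\pi_y}v.
\end{equation}

\begin{lemma}\label{lem:classical}
The admissible lists $\pi_y$ and the matrices $H_y$ can be chosen so that $E$ is an $(N-2n,\eta)$-extractor.
\end{lemma}

\begin{proof}
Fix $w\in\F_2^N$. Two independent uniform indices $i,j$ satisfy $w_i=w_j$ with probability $(1+\beta(w)^2)/2$. Conditioning on admissibility at most doubles probabilities, so a uniform admissible list $\pi$ satisfies
$$\Pr{L_\pi w=0}\leq2\left(\frac{1+\beta(w)^2}{2}\right)^{\ell}\leq2^{1-\ell}e^{\ell\beta(w)^2}.$$
An independent uniform matrix $H$ sends any given nonzero vector to zero with probability $2^{-m_0}$. Therefore
$$\Pr{HL_\pi w=0}\leq p(w):=2^{-m_0}\left(1+2^{1-s}e^{\ell\beta(w)^2}\right).$$

Choose the $D$ pairs $(\pi_y,H_y)$ independently from this distribution, and let $\theta=2^{-s/2}$. By (\ref{eq:upper}), the number of seeds $y$ with $E(w,y)=0$ exceeds $(1+\theta)Dp(w)$ with probability at most
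$$e^{-\theta^2Dp(w)/3}\leq e^{-D2^{-\ell}/3}\leq e^{-N}.$$
There are only $2^N$ vectors $w$. Hence we may fix the pairs $(\pi_y,H_y)$ so that
\begin{equation}\label{eq:kernel}
\Pr{E(w,Y)=0}\leq(1+\theta)\,p(w)\qquad\mbox{for all }w\in\F_2^N.
\end{equation}

Let $V,V'$ be independent and uniform on a set of size $2^{N-2n}$, and let $P$ be the law of $(Y,E(V,Y))$. We use, in this order, the linearity of $E(\cdot,y)$, inequality (\ref{eq:kernel}) and inequality (\ref{eq:mgf}):
\begin{align*}
D2^{m_0}\sum_{y,z}P(y,z)^2&=2^{m_0}\,\Pr{E(V+V',Y)=0}\\
&\leq(1+\theta)\left(1+2^{1-s}\,\Ex{e^{\ell\beta(V+V')^2}}\right)\\
&\leq(1+\theta)(1+4\theta)\leq1+9\theta.
\end{align*}
By (\ref{eq:collision}), the distance from $P$ to the uniform distribution is at most $\frac32\sqrt\theta\leq\eta$.
\end{proof}

\subsection{The quantum attack}

\begin{lemma}\label{lem:quantum}
For any admissible lists $\pi_y$ and any matrices $H_y$, there is an $(r,\eta)$-attack on the function (\ref{eq:defE}) with $\log r\leq120\,n\,(\log b)/b$.
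\end{lemma}

\begin{proof}
We first describe an attack that uses $N$ qubits, and then compress it. Let $\rho=1/b^2\leq1/4$. For $v\in\F_2^N$, define the product state
$$\varphi_v=\bigotimes_{i=1}^N\left(\sqrt{1-\rho}\,\ket{0}+(-1)^{v_i}\sqrt{\rho}\,\ket{1}\right).$$

\medskip\noindent{\em The measurement.} Fix a seed $y$. The clean pairs of $\pi_y$ are disjoint. On each clean pair $(i,j)$ we measure qubits $i$ and $j$ in the orthonormal basis
$$\ket{00},\qquad\ket{11},\qquad\chi_a=\frac{\ket{01}+(-1)^a\ket{10}}{\sqrt2}\quad(a\in\F_2).$$
In the state $\varphi_v$, the amplitude of $\chi_a$ on these two qubits is
$$\sqrt{\rho(1-\rho)/2}\,\left((-1)^{v_j}+(-1)^{a+v_i}\right).$$
So the outcome $\chi_a$ has probability $2\rho(1-\rho)\geq\rho$ if $a=v_i+v_j$, and probability zero otherwise. The outcomes for different clean pairs are independent.

Let $J\subset[\ell]$ be the set of clean pairs whose outcome is $\chi_0$ or $\chi_1$, and write $\chi_{a_t}$ for the outcome of $t\in J$. We {\em accept} a string $z\in\F_2^{m_0}$ if $|J|\geq2s$ and
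$$z\in\left\{H_y\xi\,:\,\xi\in\F_2^\ell,\ \xi_t=a_t\mbox{ for all }t\in J\right\}.$$
Let $\Pi(y,z)$ be the sum of the orthogonal projections associated with those outcomes of the whole measurement for which $z$ is accepted.

Each outcome accepts at most $2^{\ell-2s}=2^{m_0-s}$ strings. Since the projections of all the outcomes add up to the identity,
\begin{equation}\label{eq:sound}
2^{-m_0}\sum_z\Pi(y,z)\preceq2^{-s}I.
\end{equation}
On the other hand, in the state $\varphi_v$ we have $a_t=(L_{\pi_y}v)_t$ for all $t\in J$ with probability one. The string $E(v,y)$ is therefore accepted whenever $|J|\geq2s$. Now $|J|$ is a sum of independent indicators with mean at least $\rho\ell/2=4s$, so (\ref{eq:lower}) gives
\begin{equation}\label{eq:complete}
\varphi_v^*\,\Pi(y,E(v,y))\,\varphi_v\geq1-e^{-s/2}.
\end{equation}

\medskip\noindent{\em Compression.} Let $\mathcal{H}$ be the span of the computational basis vectors of Hamming weight at most $2\rho N=48n/b$. Let $r$ be its dimension and $P_{\mathcal H}$ the orthogonal projection onto it. The bound $\sum_{i\leq h}\binom Ni\leq(eN/h)^h$, valid for $0<h\leq N$, shows that
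$$\log r\leq\frac{48n}{b}\,\log\frac{eb^2}{2}\leq\frac{120\,n\log b}{b}.$$
The Hamming weight of a computational basis measurement of $\varphi_v$ is binomial with parameters $N$ and $\rho$. By (\ref{eq:upper}) with $\theta=1$, and since $n\geq8b^2s$,
$$1-\|P_{\mathcal H}\varphi_v\|^2\leq e^{-\rho N/3}=e^{-8n/b}\leq e^{-s}.$$
Define vectors in $\mathcal{H}\cong\C^r$ and operators on $\mathcal{H}$ by
$$\psi_v=\frac{P_{\mathcal H}\varphi_v}{\|P_{\mathcal H}\varphi_v\|},\qquad F(y,z)=P_{\mathcal H}\,\Pi(y,z)\,P_{\mathcal H}.$$
Then $0\preceq F(y,z)\preceq I$, and (\ref{eq:sound}) gives $2^{-m_0}\sum_zF(y,z)\preceq2^{-s}I\preceq\eta I$. Finally, $|\psi_v^*\varphi_v|=\|P_{\mathcal H}\varphi_v\|$, so (\ref{eq:pure}) and (\ref{eq:complete}) imply
$$\psi_v^*\,F(y,E(v,y))\,\psi_v=\psi_v^*\,\Pi(y,E(v,y))\,\psi_v\geq1-2e^{-s/2}\geq1-\eta.$$
Both conditions in (\ref{eq:attack}) hold.
\end{proof}

Lemmas \ref{lem:classical} and \ref{lem:quantum} together prove Theorem \ref{thm:tool}.

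\section{Final remarks}\label{sec:final}

\noindent{\em Explicit constructions.} Our extractors are obtained by the probabilistic method. This suffices for Question \ref{q:main}, which concerns all extractors. We do not have a deterministic polynomial-time construction. The main obstacle is the map $G$ used to restrict the inputs.

\medskip\noindent{\em The amount of quantum storage.} Taking $b$ as large as Theorem \ref{thm:main} permits gives an attack that stores
$$O\left(n\,\sqrt{\frac{\log(1/\eps)}{k}}\,\log k\right)$$
qubits. We do not know whether the exponent of $k$ can be improved. Nor do we know whether a counterexample can have the optimal seed length $\log n+2\log(1/\eps)+O(1)$.

\medskip\noindent{\em Random functions.} Theorem \ref{thm:main} shows that nearly optimal classical parameters do not by themselves guarantee security against quantum side information. It does not decide whether a uniformly random function with such parameters is quantum-proof. A proof that it is would have to use more than the classical extractor property at these parameters.

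\begin{thebibliography}{99}

\bibitem{AL} J.~M. Arrazola and N.~L\"utkenhaus. Quantum communication with coherent states and linear optics. {\em Physical Review A} 90, 042335, 2014.

\bibitem{BJK} Z.~Bar-Yossef, T.~S. Jayram and I.~Kerenidis. Exponential separation of quantum and classical one-way communication complexity. {\em SIAM Journal on Computing} 38, 2008.

\bibitem{BFS} M.~Berta, O.~Fawzi and V.~B. Scholz. Quantum-proof randomness extractors via operator space theory. {\em IEEE Transactions on Information Theory} 63, 2017.

\bibitem{BFS2} M.~Berta, O.~Fawzi and V.~B. Scholz. Semidefinite programs for randomness extractors. In {\em Proceedings of TQC}, 2015.

\bibitem{DPVR} A.~De, C.~Portmann, T.~Vidick and R.~Renner. Trevisan's extractor in the presence of quantum side information. {\em SIAM Journal on Computing} 41, 2012.

\bibitem{GLSS} A.~Garg, Y.~T. Lee, Z.~Song and N.~Srivastava. A matrix expander Chernoff bound. In {\em Proceedings of STOC}, 2018.

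\bibitem{GKKRW} D.~Gavinsky, J.~Kempe, I.~Kerenidis, R.~Raz and R.~de Wolf. Exponential separation for one-way quantum communication complexity, with applications to cryptography. {\em SIAM Journal on Computing} 38, 2008.

\bibitem{ILL} R.~Impagliazzo, L.~A. Levin and M.~Luby. Pseudo-random generation from one-way functions. In {\em Proceedings of STOC}, 1989.

\bibitem{KT} R.~K\"onig and B.~M. Terhal. The bounded-storage model in the presence of a quantum adversary. {\em IEEE Transactions on Information Theory} 54, 2008.

\bibitem{NZ} N.~Nisan and D.~Zuckerman. Randomness is linear in space. {\em Journal of Computer and System Sciences} 52, 1996.

\bibitem{OD} R.~O'Donnell. {\em Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{Oli} R.~I. Oliveira. Concentration of the adjacency matrix and of the Laplacian in random graphs with independent edges. arXiv:0911.0600, 2009.

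\bibitem{RT} J.~Radhakrishnan and A.~Ta-Shma. Bounds for dispersers, extractors, and depth-two superconcentrators. {\em SIAM Journal on Discrete Mathematics} 13, 2000.

\bibitem{RK} R.~Renner and R.~K\"onig. Universally composable privacy amplification against quantum adversaries. In {\em Proceedings of TCC}, 2005.

\bibitem{Sch} B.~Schumacher. Quantum coding. {\em Physical Review A} 51, 1995.

\bibitem{TS} A.~Ta-Shma. Extractors against classical and quantum adversaries. Tutorial at QCrypt, 2013.

\bibitem{Z} D.~Zuckerman. Randomness-optimal oblivious sampling. {\em Random Structures and Algorithms} 11, 1997.

\end{thebibliography}

\end{document}
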